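\documentclass[12pt]{amsart}

\usepackage{fullpage}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand\Z{{\mathbb Z}}
\newcommand\R{{\mathbb R}}
\newcommand\CL{{\mathcal L}}
\newcommand\CF{{\mathcal F}}
\newcommand\CV{{\mathcal V}}
\newcommand\eps{\varepsilon}
\newcommand\tO{\widetilde O}
\renewcommand\theenumi{\roman{enumi}}

\title{Growth series of free metabelian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The standard growth series of a free metabelian group of sufficiently large rank is shown to be
irrational, and to be transcendental if the rank is also even.
\end{abstract}

\maketitle

\section{Introduction}

Consider a group with a fixed finite generating set, and let $s_n$ be the number of its elements
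of word length $n$. The {\em growth series} of the group is
$$
  S(z)=\sum_{n\ge0}s_nz^n .
$$
It is {\em rational} exactly when the numbers $s_n$ eventually satisfy a linear recurrence with
constant coefficients, and {\em transcendental} if it is not algebraic over $\mathbb Q(z)$.

Both possibilities occur among metabelian groups. With their usual generators, the groups
$BS(1,n)$ and $\Z_2\wr\Z$ have rational growth series \cite{CEG,Parry}, while the five-dimensional
Heisenberg group has a transcendental one \cite{Stoll}. These results rest on a good description
of geodesics. In the free metabelian group $M_r$ of rank $r\ge2$, word length is given by the
solution of a Steiner tree problem \cite{DLS}, and computing it is NP-hard \cite{MRUV}.
Lower bounds for growth rates of free solvable groups were found in \cite{AGG}.
As far as we know, the question whether the growth series of $M_r$ is rational has not been
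decided for any $r\ge2$.

We answer this question for all but finitely many ranks. There is an absolute constant $r_0$
such that, with respect to a free basis:
\begin{itemize}
\item
the growth series of $M_r$ is not rational for every $r\ge r_0$;
\item
the growth series of $M_r$ is transcendental for every even $r\ge r_0$.
\end{itemize}
We do not compute $r_0$. The method does not reach small ranks, and in particular the case $r=2$
remains open.

The proof shows that $1/S(z)$ converges absolutely on the circle of convergence of $S(z)$ but
still has a singularity there. We write $1/S(z)$ as a signed count of words covered by forbidden
subwords, as in \cite{Anick,GJ}. This count plays the role of the lace expansion of Brydges and
Spencer \cite{BS} for self-avoiding walks. Two other tools come from that subject: the continuity
argument for convergence in high dimensions \cite{Slade,MS} and the comparison with walks of finite
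memory \cite{Kesten}. The step specific to $M_r$ is Proposition~\ref{pr:links}, which limits the
distance at which two parts of a word can interact through a Steiner tree.

\subsection*{Preliminaries: flows and normal words}

Put $q=2r$ and let $X=\{a_1^{\pm1},\dots,a_r^{\pm1}\}$, where $a_1,\dots,a_r$ is a free basis of
$M_r$. Words over $X$ need not be reduced. A word $w$ traces a path in the grid $\Z^r$ starting at
$0$. We write $w(i)$ for its position at time $i$, $\bar w$ for its endpoint, and $w[i,j]$ for the
subword read between times $i$ and $j$. The $\ell^1$-norm on $\Z^r$ is denoted by $\|\cdot\|$.
A word is {\em $R$-closed} if $\|\bar w\|\le R$, and {\em closed} if $\bar w=0$.
Logarithms are to base $2$.

The {\em flow} $\sigma(w)$ assigns to each oriented edge the signed number of times that $w$
passes it. Two words are equal in $M_r$ precisely when their flows agree \cite{DLS,MRUV}.
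Let $H(w)$ be the graph traced by $w$, and let $K(w)$ be its subgraph formed by the vertex $0$ and
the edges with nonzero flow. Note that $\bar w$ is a vertex of $K(w)$. Let $E(w)$ be the set of
the remaining edges of $H(w)$. We use the following description of geodesics \cite{DLS,MRUV}.
\begin{itemize}
\item[(G)]
A geodesic word $w$ passes each edge $e$ of $K(w)$ exactly $|\sigma(w)(e)|$ times and each edge
of $E(w)$ exactly twice. Moreover, $E(w)$ has the least cardinality among the sets of edges whose
addition makes $K(w)$ connected.
\end{itemize}
Indeed, no word with the given flow can be shorter than this, and an Euler trail attains the
bound. By minimality, if $w$ is geodesic then each edge of $E(w)$ is a bridge of $H(w)$, and each
vertex of $H(w)$ outside $K(w)$ has degree at least $2$.

Order $X$ linearly, and order words first by length and then lexicographically. A word is
{\em normal} if it is the least word representing its element of $M_r$. Normal words are geodesic
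and their subwords are normal. A word is {\em almost normal} if all its proper subwords are
normal, and an {\em obstruction} if it is almost normal but not normal.

From now on $s_n$ and $S(z)$ refer to $M_r$, and $\rho$ is the radius of convergence of $S(z)$.
Positive words are geodesic and have distinct flows, so $r^n\le s_n\le q^n$. Since
$s_{m+n}\le s_ms_n$, we have
\begin{equation}\label{eq:rho}
  1\le q\rho\le2,\qquad s_n\rho^n\ge1 .
\end{equation}
Let $c_n(p)$ be the number of normal words $w$ of length $n$ with $\bar w=p$. Then
$c_{m+n}\le c_m*c_n$, where $*$ is convolution on $\Z^r$. As $c_n$ counts group elements, it is
invariant under signed permutations of the coordinates.

\section{The growth series}

We start with the shape of obstructions. A {\em $1$-loop} is a nonempty closed word. For
$\ell\ge2$, an {\em $\ell$-loop} is a word
$$
  x_1\gamma_1x_2\gamma_2\cdots x_\ell\,\gamma_\ell\,
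  x_\ell^{-1}\gamma_{\ell+1}\cdots x_2^{-1}\gamma_{2\ell-1}x_1^{-1},
$$
where $x_i\in X$ and the $\gamma_i$ are closed, possibly empty, words.
An {\em $\ell$-link} is an almost normal word $v$ that is the union of two subwords, called its
{\em pieces}, one of which is an $\ell$-loop while the other is $(10\ell\log|v|)$-closed.
The pieces may overlap or coincide. A {\em link} is an $\ell$-link for some $\ell\ge1$.

\begin{proposition}\label{pr:links}
Every letter of an obstruction $u$ lies in a subword of $u$ that is a link.
\end{proposition}

\begin{proof}
Write $u=u_1xu_2$, where $x$ is the given letter. Let $t=|u_1|$ and let $e$ be the edge from
$u(t)$ to $u(t+1)$. If some vertex is visited both at a time $\le t$ and at a time $\ge t+1$,
then $x$ lies in a closed subword, which is a $1$-link. Assume that there is no such vertex.

Then $H(u)$ consists of $H(u_1)$, a disjoint translate of $H(u_2)$, and the edge $e$. In the same
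way, $K(u)$ consists of $K_1=K(u_1)$, a translate $K_2$ of $K(u_2)$, and $e$. The words $u_1$ and
$u_2$ are normal. Hence every edge of $E(u)$ is a bridge of $H(u)$ and is passed exactly twice.
Call the vertices of $K(u)$ {\em terminals}.

Let $u'$ be the normal word equal to $u$ in $M_r$. We claim that $H(u')-e$ contains a path from
$K_1$ to $K_2$. If not, $e$ is a bridge of $H(u')$ separating $K_1$ from $K_2$. By (G) the word
$u'$ passes $e$ once, so $u'=u_1'xu_2'$ with $\sigma(u_i')=\sigma(u_i)$. Then $u_i\le u_i'$ and
$u\le u'$, which is impossible because $u$ is not normal.

Take a shortest such path. Its edges lie in $E(u')$ and its inner vertices are not terminals.
Add to it all edges of $H(u')$ that can be reached from its inner vertices without passing through
a terminal. The resulting graph $T$ consists of bridges of $H(u')$. It is therefore a tree, its
leaves are exactly its terminals, and it has leaves in both $K_1$ and $K_2$. Call the vertices of
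$T$ of degree other than $2$ {\em nodes}, and the paths between neighbouring nodes {\em segments}.
Root $T$ at the leaf $o$ that is closest to $0$ in $H(u')$.

For each terminal $p$ fix a time $\tau(p)$ with $u(\tau(p))=p$. Let $\ell(p)$ be the largest
$\ell$ such that the time interval of some $\ell$-loop in $u$ contains $\tau(p)$, or $0$ if there
is no such loop. We show that
\begin{equation}\label{eq:segment}
  \text{every segment between $o$ and a leaf $p\ne o$ has length at most $\ell(p)$.}
\end{equation}
Deleting such a segment splits $H(u')$ into two components, one containing $0$ and the other
containing $p$. A simple path from $0$ to $p$ in $H(u)$ has a subpath $e_1\cdots e_\ell$ that
joins terminals of different components and has no inner terminals. Its edges lie in $E(u)$.
Replacing the segment by this subpath keeps $K(u)$ connected, so by (G) the segment has length at
most $\ell$. Each $e_i$ separates $0$ from $p$ in $H(u)$. Thus all visits to $p$, and both passages
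of $e_{i+1}$ if $i<\ell$, take place between the two passages of $e_i$. The subword from the first
to the second passage of $e_1$ is then an $\ell$-loop containing the time $\tau(p)$.
This proves \eqref{eq:segment}.

Put $\Delta(p)=t+1-\tau(p)$ for $p\in K_1$ and $\Delta(p)=\tau(p)-t$ for $p\in K_2$. On each $K_i$
these are distinct positive integers. Let $y\ne o$ be a node such that all leaves at or below $y$
lie in the same $K_i$, and let $h(p)$ be the number of segments between $y$ and such a leaf $p$.
Every inner node has at least two children, so
$$
  \sum_p2^{-h(p)}\ge1>\sum_p(\Delta(p)+1)^{-2}.
$$
Hence $h(p)\le2\log(\Delta(p)+1)$ for one of these leaves. By \eqref{eq:segment}, the distance
from this leaf to the parent of $y$ is at most
\begin{equation}\label{eq:kraft}
  \ell(p)\bigl(1+2\log(\Delta(p)+1)\bigr).
\end{equation}

If all leaves other than $o$ lie in the same $K_i$, apply \eqref{eq:kraft} to the child of $o$ to
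get a leaf $p$, and put $p'=o$. Otherwise take a lowest node that has leaves from both $K_1$ and
$K_2$ below it. One of its children has only leaves from $K_1$ and another has only leaves from
$K_2$. Apply \eqref{eq:kraft} to both, and name the two leaves $p,p'$ so that
$\ell(p)\ge\ell(p')$.

In either case the subword between the times $\tau(p)$ and $\tau(p')$ contains the letter $x$.
Its length $n$ is at least $\Delta(p)$ and $\Delta(p')$, so
$$
  \|p-p'\|\le2\ell(p)\bigl(1+2\log(n+1)\bigr).
$$
Let $v$ be the union of this subword with an $\ell(p)$-loop containing the time $\tau(p)$. Since
$|v|\ge\max(n,2)$, the right side is at most $10\ell(p)\log|v|$. Thus $v$ is a link.
\end{proof}

A nonempty word is {\em linked} if each of its letters lies in a subword that is a link.
A {\em block} is a word $v_-vv_+$, where $v$ is a link, called the {\em core}, and $v_\pm$ are
normal words of length at most $|v|$. The next lemma is a Vitali-type covering argument.

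\begin{lemma}\label{le:cover}
Let $\CF$ be a family of links in a word $w$ that covers all letters of $w$.
\begin{enumerate}
\item
The word $w$ is a concatenation of blocks with cores in $\CF$.
\item
Every subword of $w$ has the form $u_-u_0u_+$, where $u_0$ is linked or empty and $u_\pm$ are
proper, possibly empty, subwords of members of $\CF$. In particular, $u_\pm$ are normal.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $v=w[i,j]$ be a longest member of $\CF$, and let $w[i',j']$ be the union of the members
that share a letter with $v$. The words $w[i',i]$ and $w[j,j']$ are proper subwords of members, so
they are normal and no longer than $v$. The members that contain a letter of $w[0,i']$ share no
letter with $v$, so their union is $w[0,i'']$ with $i'\le i''\le i$ (we put $i''=0$ if $i'=0$).
Define $j''$ symmetrically. Then $w[i'',j'']$ is a block, and induction on the length applies to
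the two remaining parts of $w$.

(ii) A member that is not contained in the subword $u$ meets it in a prefix or a suffix of $u$.
Take the longest prefix and the longest suffix that arise in this way. If they cover $u$, shorten
one of them and let $u_0$ be empty. Otherwise let $u_0$ be the union of the members that contain a
letter lying between them.
\end{proof}

For $2\le N\le\infty$ let $\CL_N$ be the set of words that contain no obstruction of length at
most $N$. Thus $\CL_\infty$ is the set of normal words. Define integers $\mu_N(w)$ by the identity
\begin{equation}\label{eq:mu}
  \Bigl(\sum_w\mu_N(w)\,w\Bigr)\Bigl(\sum_{w\in\CL_N}w\Bigr)=1
\end{equation}
of formal series in $q$ noncommuting letters. Then $\mu_N$ equals $1$ on the empty word and $-1$
on letters, and $\mu_N(w)=\mu_\infty(w)$ for $|w|\le N$. The following facts are standard
(compare \cite{Anick,GJ}).

\begin{lemma}\label{le:mu}
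We have $|\mu_N(w)|\le1$. If $|w|\ge2$ and $\mu_N(w)\ne0$, then $w$ is covered by obstructions of
length at most $N$, and hence by links of length at most $N$.
\end{lemma}

\begin{proof}
Put $h(j)=\sum_{i=0}^j\mu_N(w[0,i])$, so that $h(-1)=0$ and $h(0)=1$. For $j\ge1$ let $i$ be least
with $w[i,j]\in\CL_N$. Then \eqref{eq:mu} gives $h(j)=h(i-1)$. Hence $h$ takes only the values $0$
and $1$, and $|\mu_N(w)|\le1$.

Next, $\mu_N(w)$ is the sum of $(-1)^k$ over all ways to cut $w$ into $k$ nonempty words of
$\CL_N$. Suppose that a time $0<t<|w|$ is not interior to any obstruction of length at most $N$.
Then inserting or removing a cut at $t$ cancels the terms in pairs. The last assertion follows
from Proposition~\ref{pr:links}.
\end{proof}

We now estimate the number of linked words. For $z\ge0$, the {\em weight} of a set of words is the
sum of $z^{|w|}$ over the set. For $\xi\in\R^r$ put
$$
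  G(z,\xi)=\sum_{n,p}c_n(p)e^{i\xi\cdot p}z^n,\qquad D(\xi)=\frac1r\sum_{j=1}^r\cos\xi_j ,
$$
and for $0\le z<\rho$ put
$$
  f(z)=\max_{\zeta\in\mathbb C,\ |\zeta|\le1}\ \max_\xi\ |1-\zeta D(\xi)|\,|G(\zeta z,\xi)| .
$$
Throughout, $\eps=1/200$.

\begin{lemma}\label{le:weights}
There is an absolute constant $r_0\ge100$ with the following property. If $r\ge r_0$,
$0\le z<\rho$ and $f(z)\le5$, then:
\begin{enumerate}
\item
$s_nz^n\le15(n+1)$.
\item
For $1\le d\le r$, $R\ge1$ and $p\in\Z^r$, the almost normal words $w$ of length $n$ with
$\|\bar w-p\|\le R$ have weight at most $C_dR^d(n+1)^{-d/2}$, where $C_d$ depends only on $d$.
\item
For $\ell\ge2$, the almost normal $\ell$-loops have weight at most $4^{-\ell}$.
\item
The sum of $|w|^{20}z^{|w|}$ over all blocks is at most $\eps/2$, and over all linked words it is
at most $\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $t=n/(n+1)$, so that $t^n\ge1/3$. Then (i) follows from $s_n(tz)^n\le G(tz,0)\le5/(1-t)$.

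(ii) We may assume that $n\ge1$. Let $\phi\colon\Z^r\to\Z^d$ send the $j$th basis vector to the
basis vector with index $j$ modulo $d$. For $\kappa\in[-\pi,\pi]^d$ define $\xi$ by
$\xi\cdot p=\kappa\cdot\phi(p)$. We have $c_n\le c_{n_0}*\dots*c_{n_d}$ whenever
$n_0+\dots+n_d=n$. Hence, for each $y\in\Z^d$, Fourier inversion gives
$$
  \binom{n+d}{d}(tz)^n\sum_{\phi(p)=y}c_n(p)
  \le\int_{[-\pi,\pi]^{d+1}}\frac{5^{d+1}}{|1-te^{i\theta}D(\xi)|^{d+1}}\,
  \frac{d\theta\,d\kappa}{(2\pi)^{d+1}} .
$$
Adding $\pi$ to all variables preserves the integrand and changes the sign of $D$, so it suffices
to integrate over the set where $D\ge0$. There $|1-te^{i\theta}D|$ is at least each of $1-t$,
$|\theta|/\pi$ and $1-D$. Moreover,
$$
  1-D(\xi)\ge\frac1{2d}\sum_{j=1}^d(1-\cos\kappa_j).
$$
Up to a factor depending only on $d$, the integral is therefore at most
$$
  \int_{\R^{d+1}}\Bigl(\frac1{n+1}+|\theta|+|\kappa|^2\Bigr)^{-d-1}d\theta\,d\kappa ,
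$$
which by scaling is a constant multiple of $(n+1)^{d/2}$. So
$z^n\sum_{\phi(p)=y}c_n(p)\le C_d(n+1)^{-d/2}$. The image under $\phi$ of a ball of radius $R$ has
at most $(2R+1)^d$ points, which proves (ii) for normal words. A nonempty almost normal word is a
normal word followed by a letter, and $qz\le2$. So (ii) holds in general with a larger $C_d$.

In the rest of the proof we use (ii) with $d=100$, and $C$ denotes absolute constants.

(iii) By (ii), the closed normal words have weight at most $C$. In an almost normal $\ell$-loop
the words $\gamma_i$ are normal. So these loops have weight at most
$(qz^2)^\ell C^{2\ell}\le(4C^2/q)^\ell$, and this is at most $4^{-\ell}$ for large $r$.

(iv) Let $W_n$ be the weight of the links of length $n\ge2$. Put $L=\lceil\log^2n\rceil+1$ and
$R=10L\log n$. Such a link contains either an $\ell$-loop with $\ell\ge L$ or an $R$-closed piece
of length at least $n/2$. The parts of the link on the two sides of this subword are normal, and
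by (i) they contribute a factor of at most $Cn^4$. Hence
$$
  W_n\le Cn^4\bigl(4^{-L}+R^{100}n^{-50}\bigr)\le Cn^{-40}.
$$
A link contains two mutually inverse letters, so also $W_n\le n^2q^{n-1}z^n\le n^22^n/q$. By (i),
the sum over blocks is at most
$$
  C\sum_{n\ge2}n^{24}\min\bigl(n^{-40},\,n^22^n/q\bigr).
$$
This tends to $0$ as $r\to\infty$, and we choose $r_0$ so that it is at most $\eps/2$. Blocks have
length at least $2$, so the length of a concatenation of blocks is at most the product of their
lengths. By Lemma~\ref{le:cover}(i), the sum over linked words is at most
$\sum_{k\ge1}(\eps/2)^k\le\eps$.
\end{proof}

Fix $r\ge r_0$ for the rest of the paper. For $n\ge2$ put
$$
  \Pi_n(p)=\sum_{|w|=n,\ \bar w=p}\mu_\infty(w),\qquad \pi_n=\sum_p\Pi_n(p).
$$
By \eqref{eq:mu} we have the identities of formal series
\begin{equation}\label{eq:inverse}
  \frac1{G(z,\xi)}=1-qzD(\xi)+\sum_{n\ge2}\sum_p\Pi_n(p)e^{i\xi\cdot p}z^n,\qquad
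  \frac1{S(z)}=1-qz+\sum_{n\ge2}\pi_nz^n .
\end{equation}
Denote the last series by $P(z)$. The first identity shows that $\Pi_n$, like $c_n$, is invariant
under signed permutations.

\begin{proposition}\label{pr:bootstrap}
We have $f(z)\le4$ for all $0\le z<\rho$. Consequently, statements {\rm(i)--(iv)} of
Lemma~\ref{le:weights} hold for $z=\rho$.
\end{proposition}

\begin{proof}
If $qz\le1/2$, then $|G(\zeta z,\xi)|\le2$ and $f(z)\le4$. Since $f$ is continuous, it is enough
to show that $f(z)\le5$ implies $f(z)\le4$ when $qz\ge1/2$. In this case
Lemmas~\ref{le:mu} and~\ref{le:weights} give $\sum_{n,p}n^2|\Pi_n(p)|z^n\le\eps$.

Let $e_p(\xi)$ be the average of $\cos(\xi\cdot p')$ over the images $p'$ of $p$ under signed
permutations. By \eqref{eq:inverse},
\begin{equation}\label{eq:infrared}
  \frac1{G(\zeta z,\xi)}=\frac1{S(z)}+qz\bigl(1-\zeta D(\xi)\bigr)
  -\sum_{n,p}\Pi_n(p)z^n\bigl(1-\zeta^ne_p(\xi)\bigr).
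\end{equation}
Only points with $\|p\|\le n$ and $\|p\|\equiv n\pmod2$ contribute. For these points we claim that
$$
  |1-\zeta^ne_p(\xi)|\le3n^2|1-\zeta D(\xi)| .
$$
Neither side changes if we replace $\zeta$ by $-\zeta$ and add $\pi$ to all coordinates of $\xi$.
So we may assume that $D\ge0$. Then $1-D\le|1-\zeta D|$ and $|1-\zeta|\le2|1-\zeta D|$. The
inequality $1-\cos(t_1+\dots+t_m)\le m\sum_i(1-\cos t_i)$ gives $1-e_p\le n^2(1-D)$. The claim now
follows from $|1-\zeta^ne_p|\le n|1-\zeta|+(1-e_p)$.

Since $S(z)>0$ and $\operatorname{Re}(1-\zeta D)\ge0$, the right side of \eqref{eq:infrared} has
modulus at least $(qz-3\eps)|1-\zeta D|\ge|1-\zeta D|/4$. Thus $f(z)\le4$. For the last statement,
let $z$ increase to $\rho$.
\end{proof}

Unless stated otherwise, weights are now taken at $z=\rho$, and implied constants may depend on
$r$. The series $P(z)$ converges absolutely for $|z|\le\rho$, and $P(\rho)=0$ because
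$S(\rho)=\infty$ by \eqref{eq:rho}. Put
$$
  \alpha(n)=(n+1)^{-r/2},\qquad b_n=\rho^{2n}\sum_pc_n(p)^2 .
$$

\begin{corollary}\label{co:spheres}
We have $s_n\rho^n\le2$ for all $n$, and $b_n/\alpha(n)$ lies between two positive constants.
\end{corollary}

\begin{proof}
From $P(\rho)=0$ we get
$$
  P(\rho\zeta)=(1-\zeta)\Bigl(q\rho-\sum_{n\ge2}\pi_n\rho^n(1+\zeta+\dots+\zeta^{n-1})\Bigr).
$$
Here $q\rho\ge1$, and the coefficients of the subtracted series have $\ell^1$-norm at most $\eps$.
So the coefficients of the inverse of the second factor have $\ell^1$-norm at most $2$. Their
partial sums are the numbers $s_n\rho^n$. Together with Lemma~\ref{le:weights}(ii) for $d=r$, this
also gives $b_n=O(\alpha(n))$.

Let $|p|$ be the Euclidean norm. Taking the Laplacian of the first identity in \eqref{eq:inverse}
at $\xi=0$, where all first derivatives vanish by symmetry, we obtain
$$
  \sum_{n,p}|p|^2c_n(p)z^n=S(z)^2\Bigl(qz-\sum_{n,p}|p|^2\Pi_n(p)z^n\Bigr).
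$$
Hence $\rho^n\sum_p|p|^2c_n(p)\le12(n+1)$. Since $s_n\rho^n\ge1$, the function $\rho^nc_n$ has
mass at least $1/2$ on the ball $|p|^2\le24(n+1)$. This ball has $O(1/\alpha(n))$ points, and the
Cauchy--Schwarz inequality gives the lower bound for $b_n$.
\end{proof}

We need two sharper estimates, one from above and one from below. The first says that long linked
words are about as rare as closed normal words of the same length. The notation $\tO$ allows an
extra factor equal to a fixed power of $\log n$, or of $\log N$ in bounds stated in terms of $N$.

\begin{proposition}\label{pr:upper}
We have
$$
  |\pi_n|\rho^n=\tO(n^{-r/2})\qquad\text{and}\qquad
  \sum_{|w|>N}|\mu_N(w)|\rho^{|w|}=\tO(N^{-r/2}).
$$
\end{proposition}

\begin{proof}
Let $2\le N\le\infty$, and consider the words $w$ of length $n\ge2$ with $\mu_N(w)\ne0$. For each
of them choose a covering family $\CF$ of links of length at most $N$, together with their pieces.
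Put $L=\lceil\log^2n\rceil+1$ and $R=10L\log n$. We use two bounds repeatedly.
\begin{itemize}
\item[(a)]
The words of length $m$ that occur as subwords of linked words have weight $O(m+1)$. This follows
from Lemma~\ref{le:cover}(ii), Lemma~\ref{le:weights}(iv) and Corollary~\ref{co:spheres}.
\item[(b)]
The almost normal words of length $m$ that end within distance $2R$ of a given point have weight
$\tO(\alpha(m))$. This is Lemma~\ref{le:weights}(ii) with $d=r$.
\end{itemize}

The words for which $\CF$ contains an $\ell$-link with $\ell\ge L$ have weight $O(n^44^{-L})$, by
(a) and Lemma~\ref{le:weights}(iii). The words for which all members of $\CF$ have length at most
$n/L$ consist of at least $L/3$ blocks, so they have weight $O(\eps^{L/3})$. Both bounds are
$O(n^{-r})$, and we discard these words.

In a remaining word all pieces are $R$-closed, and a longest piece $v$ has length at least
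$n/(2L)$. Thus $\alpha(|v|/2)=\tO(n^{-r/2})$. Write $w=uvu'$ and put $k=|u|+|u'|$. We claim that
the remaining words with a given value of $k$ have weight
\begin{equation}\label{eq:defect}
  \tO\bigl(n^{-r/2}(k+1)^{-3}\bigr),
\end{equation}
uniformly in $k$ and $N$. For $k=0$ this is (b). Let $k\ge1$. The two sides are treated in the
same way, so assume that $|u|\ge k/2$. There are three cases.

{\em Case 1: every piece has fewer than $k/20$ letters in $u$.} Then every member of $\CF$ has
fewer than $k/10$ letters in $u$. By Lemma~\ref{le:cover}(ii), $u=u_-u_0u_+$ with $u_\pm$ normal
and $u_0$ linked of length at least $k/4$. The words $u_0$ have weight $O(k^{-20})$. Given $u_0$,
the words $u_\pm$ and $u'$ contribute $O(k^3)$, and $v$ contributes $\tO(n^{-r/2})$.

{\em Case 2: $u$ contains a piece of length $m\ge k/20$.} Apply (b) to this piece and to $v$, and
apply (a) to the other three parts of $w$. There are $O(k^3)$ choices for the lengths. The total
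is $\tO(k^{6-r/2}n^{-r/2})$.

{\em Case 3: a piece $v'$ has $m\ge k/20$ letters in $u$ and is not contained in $u$.} Since
$|v'|\le|v|$, it ends inside $v$. Thus $v'=v_1v_2$ and $v=v_2v_3$, where $|v_1|=m$ and all three
words $v_i$ are nonempty and normal. The points $\bar v_1$, $-\bar v_2$ and $\bar v_3$ are within
distance $2R$ of one another. Let $j=\min(|v_2|,|v_3|)$. We may sum freely over any one of the
three words by Corollary~\ref{co:spheres} and apply (b) to the other two. For fixed lengths the
weight is therefore
$$
  \tO\bigl(\alpha(\max(m,j))\,\alpha(|v|/2)\bigr).
$$
The sum over $j$ is $\tO(k^{1-r/2}n^{-r/2})$. The choice of $m$ and of the other two parts of $w$
contributes $O(k^4)$.

Since $r\ge100$, this proves \eqref{eq:defect}. Summing over $k$ for $N=\infty$ gives the first
assertion. For finite $N$ we have $k\ge n-N$, because $|v|\le N$. So the second sum is at most
$$
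  \sum_{n>N}\Bigl(\tO\bigl(n^{-r/2}(n-N)^{-2}\bigr)+O(n^{-r})\Bigr)=\tO(N^{-r/2}).
$$
\end{proof}

The numbers $\pi_n$ are signed sums, so a lower bound must rule out cancellation. We obtain one by
comparing $\CL_\infty$ with $\CL_N$, which only requires counting words.

\begin{proposition}\label{pr:lower}
There is $c>0$ such that $\sum_{n>N}\pi_n\rho^n\ge cN^{1-r/2}$ for all large $N$.
\end{proposition}

\begin{proof}
Let $S_N(z)=\sum_{w\in\CL_N}z^{|w|}$, with radius of convergence $\rho_N\le\rho$, and let
$P_N(z)=\sum_w\mu_N(w)z^{|w|}$. The series $P_N$ converges absolutely for $|z|\le\rho$ and equals
$1/S_N$ on $[0,\rho_N)$. The coefficients of $S_N$ are submultiplicative, so $S_N(\rho_N)=\infty$
and $P_N(\rho_N)=0$. By Lemmas~\ref{le:mu} and~\ref{le:weights}(iv),
\begin{equation}\label{eq:slopes}
  q/2\le-P'(z)\le2q,\qquad q/2\le-P_N'(z)\le2q\qquad(0\le z\le\rho),
\end{equation}
and $|P_N(\rho)|=|P_N(\rho)-P(\rho)|\le2\eps N^{-20}$. Hence $\rho-\rho_N=O(N^{-20})$. Let $N$ be
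large and fix $z$ with $\rho(1-N^{-2})\le z<\rho_N$. In this proof weights are taken at $z$, and
all constants are independent of $z$ and $N$.

Put $B=\sum_{k=2N}^{3N}b_k$. By Corollary~\ref{co:spheres}, $B$ has order $N^{1-r/2}$, and
\begin{equation}\label{eq:shift}
  \sum_{k=2N}^{3N}b_{k-t}=B\bigl(1+O(|t|/N)\bigr)\qquad(|t|\le N).
\end{equation}
Let $\CV$ be the set of words
$$
  v=xy\,\gamma\delta\,yx ,
$$
where $x>y$ are letters, $\gamma$ and $\delta$ are normal words of the same length
$k\in[2N,3N]$, and $xy\gamma\delta$ is closed. Such a word is $2$-closed. It is not normal,
because the smaller word $yx\,\gamma\delta\,xy$ has the same flow.

For a given $k$, and without the condition $x>y$, the number of these words is
$$
  \sum_p(c_1*c_k)(p)^2\ge\sum_pc_{k+1}(p)^2 .
$$
At most $q\sum_pc_k(p)^2$ of them have $x=y$, and half of the others have $x>y$. Since
$z^{|v|}\ge\rho^{|v|}/2$ and $q\rho^2\le4/q$, the weight of $\CV$ is at least
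$$
  \frac{\rho^2}4\sum_{k=2N}^{3N}\Bigl(b_{k+1}-\frac4qb_k\Bigr)\ge\frac{\rho^2B}6 .
$$

Put $A=\rho^2BS(z)S_N(z)$. Give a triple $(w,v,w')\in\CL_\infty\times\CV\times\CL_N$ the weight
$z^{|wvw'|}$, and call it {\em good} if $wvw'\in\CL_N$. All triples together have weight at least
$A/6$. We show that the good ones have weight at least $A/10$.

If a triple is not good, then $wvw'$ contains an obstruction $u$ with $|u|\le N$, and $u$ lies in
none of $w,\gamma,\delta,w'$. So $u$ crosses the junction of $\gamma$ and $\delta$, or contains a
letter of the initial pair $xy$, or contains a letter of the final pair $yx$. As $|u|<k$, only one
of these three possibilities occurs.

Fix one of them and fix $u$. Remove the letters of $u$ from $w,\gamma,\delta,w'$. What is left of
$w$ and $w'$ contributes at most $S(z)S_N(z)$. What is left of $\gamma$ and $\delta$ are normal
words of lengths $k-t_1$ and $k-t_2$, with $t_i\le|u|$. Once $x$, $y$ and the position of $u$ are
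given, the sum of their endpoints is prescribed. By the Cauchy--Schwarz inequality and
\eqref{eq:shift}, they contribute at most
$$
  \sum_{k=2N}^{3N}(b_{k-t_1}b_{k-t_2})^{1/2}\le B\bigl(1+O(|u|/N)\bigr).
$$
At the junction there are at most $|u|$ positions for $u$, and the two pairs contribute at most
$q^2\rho^4\le4\rho^2$. At either pair there are at most $2|u|$ positions for $u$. In that case at
most one letter of the pair lies outside $u$, which contributes at most $q\rho\le2$, and the other
pair is determined and contributes at most $\rho^2$. Obstructions are linked, so by
Lemma~\ref{le:weights}(iv) the triples that are not good have weight at most
$$
  12A\sum_u|u|\rho^{|u|}\bigl(1+O(|u|/N)\bigr)\le13\eps A<A/15 .
$$
Let $m(W)$ be the number of good triples with $wvw'=W$. We have shown that
\begin{equation}\label{eq:first}
  \sum_Wm(W)z^{|W|}\ge A/10 .
\end{equation}

Next we show that
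\begin{equation}\label{eq:second}
  \sum_Wm(W)^2z^{|W|}=O(A).
\end{equation}
Consider two triples $(w,v,w')$ and $(w_1,v_1,w_1')$ with the same product $W$, where $v_1$ ends
no later than $v$. The word $v_1$ is not normal, so it does not lie in $w$ and hence overlaps $v$.
Therefore $W=w_0u_1u_2u_3w'$, where $w_0$ is normal and one of the following holds:
$$
  v_1=u_1u_2,\quad v=u_2u_3,\qquad\text{or}\qquad v_1=u_2,\quad v=u_1u_2u_3 .
$$
The words $w_0$ and $w'$ contribute at most $S(z)S_N(z)$. Fix one of the two alternatives and the
lengths $n_i=|u_i|\le6N+4$. Then $u_i$ is a concatenation of at most six normal words of
prescribed lengths, so the possible words $u_i$ have weight $O(1)$. If $\bar u_i$ is prescribed up
to a bounded error, their weight is $O(\alpha(n_i))$, by Lemma~\ref{le:weights}(ii) applied to the
longest factor.

In the first alternative, $\bar u_1$, $-\bar u_2$ and $\bar u_3$ are within distance $4$ of one
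another. So the weight of $(u_1,u_2,u_3)$ is $O(\alpha(n)\alpha(n'))$, where $n\ge2N$ is the
largest of the $n_i$ and $n'$ is the second largest. In the second alternative, $u_2$ is
$2$-closed and $u_1u_3$ is $4$-closed. The same bound then holds with $n=n_2\ge4N$ and
$n'=\max(n_1,n_3)$. In both, the remaining length is at most $n'$. Since
$\sum_{n'}(n'+1)\alpha(n')$ converges, the sum over all lengths is $O(N^{1-r/2})=O(B)$. This
proves \eqref{eq:second}.

If $m(W)>0$, then $W\in\CL_N\setminus\CL_\infty$. By \eqref{eq:first}, \eqref{eq:second} and the
Cauchy--Schwarz inequality, $S_N(z)-S(z)$ is at least a positive constant times $A$. Dividing by
$S(z)S_N(z)$, we get $P(z)-P_N(z)\ge c'N^{1-r/2}$ with $c'>0$. Letting $z$ increase to $\rho_N$
gives $P(\rho_N)\ge c'N^{1-r/2}$. By \eqref{eq:slopes},
$$
  -P_N(\rho)\ge\frac q2(\rho-\rho_N)\ge\frac14P(\rho_N)\ge\frac{c'}4N^{1-r/2}.
$$
On the other hand,
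$$
  -P_N(\rho)=P(\rho)-P_N(\rho)=\sum_{n>N}\pi_n\rho^n-\sum_{|w|>N}\mu_N(w)\rho^{|w|}.
$$
The last sum is $\tO(N^{-r/2})$ by Proposition~\ref{pr:upper}, and the result follows.
\end{proof}

For transcendence we use the asymptotics of algebraic series \cite[Theorem~D]{Flajolet}. Suppose
that $\sum g_nz^n$ has rational coefficients, is algebraic, and has radius of convergence
$0<\rho<\infty$. Then
\begin{equation}\label{eq:algebraic}
  g_n\rho^n=n^s\sum_{j=1}^mC_j\omega_j^n+o(n^s),
\end{equation}
where $s\in\mathbb Q\setminus\{-1,-2,\dots\}$, $m\ge1$, the $C_j$ are nonzero, and the $\omega_j$
are distinct complex numbers of modulus $1$.

\begin{theorem}\label{th:main}
Let $r\ge r_0$. The growth series of $M_r$ with respect to a free basis is not rational. If $r$ is
even, it is transcendental.
\end{theorem}

\begin{proof}
The series $P=1/S$ converges absolutely on the closed disc $|z|\le\rho$. By
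Proposition~\ref{pr:lower} its tails at $z=\rho$ do not decay exponentially, so its radius of
convergence is exactly $\rho$. A rational function with this radius of convergence has a pole on
the circle $|z|=\rho$, whereas $P$ is bounded on the disc. Hence $S$ is not rational.

Suppose that $S$ is algebraic. Then so is $P$, and \eqref{eq:algebraic} applies to the numbers
$\pi_n$. The sum $\sum_jC_j\omega_j^n$ does not tend to $0$, since its mean square is
$\sum_j|C_j|^2$. So Proposition~\ref{pr:upper} gives $s\le-r/2$. Then
$\sum_{n>N}\pi_n\rho^n=O(N^{s+1})$, and Proposition~\ref{pr:lower} gives $s\ge-r/2$. Thus
$s=-r/2$. As $s$ is not a negative integer, $r$ is odd.
\end{proof}

A regular language has a rational generating function, and an unambiguous context-free language
has an algebraic one \cite{CS}. This yields the following.

\begin{corollary}
Let $r\ge r_0$, and let $\CL$ be a language over $X$ that consists of one geodesic word for each
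element of $M_r$. Then $\CL$ is not regular. If $r$ is even, then $\CL$ is not an unambiguous
context-free language.
\end{corollary}

\end{document}
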